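# A sharp Fulton theorem for quivers and the King–Tollu–Toumazet finiteness conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Derksen and Weyman described the faces of the cone of weights of quiver semi-invariants, and proved that multiplicity one is preserved under stretching. We extend the second result to all multiplicities by finding the exact minimum of $P(1)$ over stretching polynomials $P$ of a given degree. This gives a sharp lower bound for the multiplicities on every face. We then prove two conjectures of King, Tollu and Toumazet, for all Littlewood–Richardson coefficients and all acyclic quivers: only two polynomials have $P(1)=3$, and only finitely many have any given value $P(1)$.

## 1. Introduction

All quivers have no oriented cycles. Let $\alpha$ be a dimension vector of a quiver $Q$, and let $\sigma$ be a weight with $\mathrm{SI}(Q,\alpha)_\sigma\ne0$. Then
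$$P(N)=P_{\alpha,\sigma}(N)=\dim \mathrm{SI}(Q,\alpha)_{N\sigma}$$
is a polynomial [DW2], which we call a *stretching polynomial*. Every nonzero stretched Littlewood–Richardson (LR) coefficient $c^{N\nu}_{N\lambda,N\mu}$ has this form [DW1].

### Known results

Derksen and Weyman [DW3] proved two linked theorems.

* **Face theorem.** The faces of the cone of weights of $\mathrm{SI}(Q,\alpha)$ correspond to the expansions $\alpha=\sum a_i\gamma_i$ in quiver Schur sequences, with $a_i=1$ when $\langle\gamma_i,\gamma_i\rangle<0$. The expansion is the $\sigma$-stable decomposition for $\sigma$ in the relative interior of the face. Ressayre [Re] gave another proof.
* **Generalized Fulton theorem.** If $P(1)=1$, then $P\equiv1$. The LR case is due to Knutson, Tao and Woodward [KTW], and the proof for quivers follows Belkale [Be].

Together these identify the faces on which the multiplicity is one.

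King, Tollu and Toumazet [KTT, Conjecture 3.3] made three conjectures about larger LR coefficients:

1. If $P(1)=2$, then $P(N)=N+1$.
2. If $P(1)=3$, then $P(N)=2N+1$ or $P(N)=\binom{N+2}2$.
3. Only finitely many polynomials $P$ have a given value $P(1)$.

Ikenmeyer [Ik] proved the first, and Sherman [Sh] proved it for quivers. Prasad [Pr] proved the second for rectangular Kostka numbers; he attributes its quiver version to Chindris. Garber, Pak and Slonim [GPS] proved the second and third for all Kostka numbers, where $\deg P\le P(1)-1$. They record both as open for LR coefficients. To my knowledge, no bound on $\deg P$ in terms of $P(1)\geq3$ was known for LR coefficients.

### New results

Put $m(0)=1$, $m(1)=2$, and
$$m(d)=\left\lceil \frac{d+1+\sqrt{5(d-1)}}2\right\rceil\qquad(d\ge2).$$
For $d=0,\dots,10$ the values are $1,2,3,4,5,6,6,7,8,9,9$.

**Theorem A.** A stretching polynomial of degree $d$ satisfies $P(1)\ge m(d)$. In particular, if $c=P(1)$, then
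$$d\le 2c+\tfrac32-\tfrac12\sqrt{40c-15}.$$
For every $d$, some stretched LR coefficient has degree $d$ and $P(1)=m(d)$.

The theorems of Derksen–Weyman and Sherman are the cases $c=1$ and $c=2$. The inequality $d\le c-1$ holds for $c\le5$ and first fails at $c=6$.

**Theorem B.** Let $\alpha=\sum a_i\gamma_i$ be the expansion attached to a face, and put $d_i=1-\langle\gamma_i,\gamma_i\rangle$. Every integral weight $\sigma$ in the relative interior of that face satisfies
$$\dim \mathrm{SI}(Q,\alpha)_\sigma\ \ge\ \prod_i\binom{m(d_i)+a_i-1}{a_i}.$$
For every list of pairs $(a_i,d_i)$ with $a_i=1$ when $d_i\ge2$, equality occurs for some quiver and weight.

**Theorem C.** If $P(1)=3$, then $P(N)=2N+1$ or $P(N)=\binom{N+2}2$.

**Theorem D.** For each $c$, only finitely many stretching polynomials, over all quivers, dimension vectors and weights, satisfy $P(1)=c$.

The main step shows that a general theta divisor on a quiver moduli space with stable points has rational singularities (§4). This is an analogue of a theorem of Ein and Lazarsfeld for abelian varieties [EL]. It limits the representations sharing one theta divisor (§5), which gives Theorems A–C (§§6–7). Theorem D also needs a finiteness theorem for moduli spaces of fixed dimension (§8). Domokos [Do] proved such finiteness for dimension vectors in the fundamental set, and we remove that hypothesis for acyclic quivers.

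## 2. Background

We work over $\mathbb C$. The polynomials $P$ do not depend on the field [DSW].

Let $R_\beta$ be the space of representations of dimension $\beta$, with base change group $G_\beta$. We apply weights and the Euler form to representations through their dimension vectors. The map
$$\partial_{V,W}:\bigoplus_{x\in Q_0}\operatorname{Hom}(V_x,W_x)\to\bigoplus_{a\in Q_1}\operatorname{Hom}(V_{ta},W_{ha}),\qquad \phi\mapsto(W_a\phi_{ta}-\phi_{ha}V_a)_a$$
has kernel $\operatorname{Hom}(V,W)$ and cokernel $\operatorname{Ext}(V,W)$. Write $V\perp W$ if both vanish. Vanishing of $\operatorname{Ext}(V,W)$ passes to subrepresentations of $V$ and to quotients of $W$.

Every object of the derived category $D^b(Q)$ is the direct sum of its shifted cohomology groups. If $\mathcal E$ is the triangulated subcategory generated by an exceptional sequence, every object $X$ lies in a triangle
$$E_X\to X\to\widetilde X,\qquad E_X\in\mathcal E,\quad \operatorname{RHom}(\mathcal E,\widetilde X)=0.\tag{1}$$

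We use the following published results.

**(F1) General representations [S2].** Write $\gamma\hookrightarrow\beta$ if a general, equivalently every, point of $R_\beta$ has a subrepresentation of dimension $\gamma$. This holds if and only if the generic value $\operatorname{ext}(\gamma,\beta-\gamma)$ is zero. For a general point these subrepresentations then form a variety of dimension $\langle\gamma,\beta-\gamma\rangle$. Also $\operatorname{ext}(p\alpha,q\beta)=pq\operatorname{ext}(\alpha,\beta)$, by [S2, Theorem 5.4].

**(F2) Determinants [DW1, DSW].** If $\langle\alpha,\beta\rangle=0$, put $\vartheta(V,W)=\det\partial_{V,W}$ on $R_\alpha\times R_\beta$. The functions $\vartheta^V=\vartheta(V,\cdot)$ span $\mathrm{SI}(Q,\beta)_{\langle\alpha,\cdot\rangle}$. The functions $\vartheta(\cdot,W)$ span $\mathrm{SI}(Q,\alpha)_{-\langle\cdot,\beta\rangle}$. These two spaces have the same dimension $\alpha\circ\beta$. If this number is nonzero, it counts the $\alpha$-dimensional subrepresentations of a general point of $R_{\alpha+\beta}$. For a sincere dimension vector (one with no zero entry), every nonzero weight space arises in each of these two ways.

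**(F3) Moduli [Ki].** A representation $W$ is $\sigma$-semistable if $\sigma(W)=0$ and $\sigma(W')\le0$ for all $W'\subset W$. These representations form an abelian category closed under extensions. Its simple objects are the stable ones. For $\sigma=\langle\alpha,\cdot\rangle$, semistability of $W$ means that $V\perp W$ for some $V$ of dimension $N\alpha$, $N\geq1$.

The semistable locus $R^{ss}_\beta$ has the projective good quotient
$$M(\beta,\sigma)=\operatorname{Proj}A(\beta,\sigma),\qquad A(\beta,\sigma)=\bigoplus_{N\ge0}\mathrm{SI}(Q,\beta)_{N\sigma}.$$
Its points record the multisets of stable factors. Call $\beta$ *$\sigma$-stable* if $R_\beta$ has stable points. Then $\dim M=1-\langle\beta,\beta\rangle$, and the quotient map is a principal $G_\beta/\mathbb C^*$-bundle on the stable locus.

The weight descends to an ample line bundle $L$ with $H^0(M,L^N)=\mathrm{SI}(Q,\beta)_{N\sigma}$ [Sh, Proposition 3.1]. Good quotients preserve rational singularities [Bo], so $M$ and $\operatorname{Spec}A$ have them. Hence $A$ is Cohen–Macaulay with negative $a$-invariant [Fl], and
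$$H^i(M,L^N)=0\quad\text{if } 0<i<\dim M,\quad\text{or if } i>0\text{ and }N\ge0.\tag{2}$$
Thus $P_{\beta,\sigma}(N)=\chi(L^N)$ has degree $\dim M$ and constant term $1$.

We also allow real weights, since semistability in $R_\beta$ depends on finitely many signs. Suppose $\beta$ is $\sigma$-stable, and $\theta$ is close to $\sigma$ with $\theta(\beta)=0$. Then $\beta$ is $\theta$-stable, and there is a birational morphism $M(\beta,\theta)\to M(\beta,\sigma)$.

**(F4) Stable decomposition [DW3, §3.2].** Let a general semistable point of $R_\beta$ have $b_i$ stable factors of dimension $\beta_i$, with the $\beta_i$ distinct. After reordering, general representations of dimensions $\beta_i,\beta_j$ are perpendicular for $i<j$. Moreover
$$P_{\beta,\sigma}(N)=\prod_i\binom{P_{\beta_i,\sigma}(N)+b_i-1}{b_i}.\tag{3}$$
If $\langle\beta_i,\beta_i\rangle<0$, then $b_i=1$, and this term contributes the single term $N\beta_i$ to the decomposition of $N\beta$. Otherwise it contributes $Nb_i$ copies of $\beta_i$.

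**(F5) Generalized Fulton theorem [DW3].** If $\alpha\circ\beta=1$, then $p\alpha\circ q\beta=1$ for all $p,q$.

**Lemma 2.1.** Let $\kappa\circ\rho=1$. There is an exceptional sequence $E_1,\dots,E_r$ such that a general $Y\in R_\rho$ is filtered by the $E_i$. For such $Y$, every $K\in R_\kappa$ with $K\perp Y$ satisfies $K\perp E_i$ for all $i$. The same holds with the two sides exchanged.

*Proof.* By (F5), (3) and the dimension formula, every root in the $\langle\kappa,\cdot\rangle$-stable decomposition of $\rho$ is real. So the stable factors form an exceptional sequence. If $Y'$ is a step of a Jordan–Hölder filtration of $Y$, then $\operatorname{Hom}(K,Y')=0$ and $\langle K,Y'\rangle=0$. Hence $K\perp Y'$, and $K$ is perpendicular to the factors. The other side is dual. ∎

## 3. Recovering a representation from a sheaf

Fix $\beta\ne0$ and $\sigma$ with $R^{ss}_\beta\neq\emptyset$. Write $R=R_\beta$ and $G=G_\beta$, and let $\mathcal W=(\mathcal W_x)$ be the universal representation. Call $(Q,\beta,\sigma)$ *tight* if $\beta$ is sincere and $R\setminus R^{ss}$ has codimension at least $2$. The next reduction follows ideas of Schofield [S1] and Fei [Fe].

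**Lemma 3.1.** There are an exceptional sequence $E_1,\dots,E_r$, a tight triple $(Q',\beta',\sigma')$ with $|Q'_0|=|Q_0|-r$, and an exact equivalence $\Phi:\operatorname{rep}Q'\to\bigcap E_i^\perp$ inducing an isomorphism of stacks
$$[R^{ss}_{\beta'}/G_{\beta'}]\cong[R^{ss}/G].$$
If $\Phi W'$ is stable, so is $W'$.

*Proof.* Suppose some exceptional $E$ satisfies $E\perp W$ for all $W\in R^{ss}$. By [S1, §§2–3], there is an exact equivalence $\Phi:\operatorname{rep}Q'\to E^\perp$, where $Q'$ has one vertex fewer. It induces $G\times^{G_{\beta'}}R_{\beta'}\cong\{W\in R:E\perp W\}$. Put $\sigma'=\sigma\circ\Phi$.

If $\Phi W'$ is stable or semistable, so is $W'$. Conversely, a semi-invariant of weight $N\sigma'$ on $R_{\beta'}$ gives one of weight $N\sigma$ on an open set containing $R^{ss}$. This is a section of $L^N$, so it extends to $R$. Hence the semistable loci correspond.

Repeat until no such $E$ exists. Then $\beta$ is sincere, since otherwise an indecomposable projective would serve as $E$.

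Suppose an irreducible hypersurface $\{f=0\}$ is a component of the unstable locus. Then $f$ is a semi-invariant, of some weight $\tau\ne0$. Write a nonzero element of $\mathrm{SI}(Q,\beta)_\sigma$ as $f^kg$ with $f\nmid g$. If $f'$ had weight $\tau$ and were not proportional to $f$, then $f\nmid f'$, because all invariants are constant. So $f'^kg$ would have weight $\sigma$ without vanishing on $\{f=0\}$, which is impossible.

Thus $\tau=\langle\varepsilon,\cdot\rangle$ with $\varepsilon\circ\beta=1$, and $f$ is proportional to $\vartheta^X$ for general $X\in R_\varepsilon$. Lemma 2.1 gives an exceptional $E$ with $E\perp W$ whenever $f(W)\ne0$. This is a contradiction. ∎

The next lemma uses Teleman's weight argument [Te]. Vanishing results of this kind, and their application to rigidity, are due to Belmans, Brecan, Franzen, Petrella and Reineke [BBFPR] and to Belmans and Petrella [BP]. We prove the version we need, which allows strictly semistable points.

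**Lemma 3.2.** Let $(Q,\beta,\sigma)$ be tight, and put $\mathcal B=\mathcal Hom(\mathcal W_x,\mathcal W_y)$. Then $H^i(R^{ss},\mathcal B)^G=0$ for $i>0$, and the paths from $x$ to $y$ form a basis of $H^0(R^{ss},\mathcal B)^G$.

*Proof.* Both statements hold on the affine space $R$. Indeed, the paths span by [LP], applied after adding an arrow $y\to x$, and they are independent because $\beta$ is sincere. It remains to show that the invariant local cohomology along the unstable locus vanishes.

Every $W$ has a smallest subrepresentation $T$ on which $\sigma$ is maximal. It is characterized by two open conditions: all nonzero quotients of $T$ have $\sigma>0$, and all subrepresentations of $W/T$ have $\sigma\le0$. In particular $\operatorname{Hom}(T,W/T)=0$. Let $S_\gamma$ be the locus where $T$ has dimension $\gamma$, so that $S_0=R^{ss}$.

Remove the strata $S_\gamma$, $\gamma\neq0$, in order of decreasing $\sigma(\gamma)$, breaking ties by increasing total dimension. When the turn of $S_\gamma$ comes, a $\gamma$-dimensional subrepresentation of a remaining point must equal $T$. Over the remaining open set, the incidence variety of such subrepresentations therefore maps properly and injectively. The map is unramified because $\operatorname{Hom}(T,W/T)=0$. So $S_\gamma$ is smooth and closed there, and
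$$S_\gamma=G\times^{G^+}p^{-1}(Z).$$
Here $G^+$ is the block upper triangular subgroup, $p$ projects block upper triangular representations to $R_\gamma\times R_{\beta-\gamma}$, and $Z$ is open. The normal bundle $\mathcal N$ has fibre $\operatorname{Ext}(T,W/T)$ and rank $e\ge2$.

The local cohomology sheaf of $\mathcal B$ along $S_\gamma$ is filtered by the bundles $\mathcal G_j=\mathcal B\otimes\det\mathcal N\otimes\operatorname{Sym}^j\mathcal N$. Their invariant cohomology is computed from the Levi invariants in
$$\Lambda^\bullet\mathfrak u^*\otimes H^\bullet(Z,p_*\mathcal G_j),$$
where $\mathfrak u$ is the nilradical of $\operatorname{Lie}G^+$. Let $\mathbb C^*$ act with weight $1$ on the first block and weight $0$ on the second. It acts trivially on $Z$. Its weights are at most $0$ on $\mathfrak u^*$ and $p_*\mathcal O$, equal to $-1$ on $\mathcal N$, and at most $1$ on $\mathcal B$. All weights in the displayed space are therefore at most $1-e<0$. So there are no invariants. ∎

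Now let $\sigma=\langle\alpha,\cdot\rangle$, and put $M^\vee=M(\alpha,-\langle\cdot,\beta\rangle)$. For $V\in R_\alpha$ with $\vartheta^V\ne0$, let $\mathcal F_V$ be the $G$-equivariant sheaf $\operatorname{coker}\partial_{V,\mathcal W}$ on $R^{ss}$.

**Proposition 3.3.** If $\mathcal F_V\cong\mathcal F_{V'}$ equivariantly, then $V$ and $V'$ define the same point of $M^\vee$.

*Proof.* Consider the contravariant functor $\Psi(X)=R\mathcal Hom(X,\mathcal W)$ from $D^b(Q)$ to the derived category of $[R^{ss}/G]$. We have $\Psi(V)=\mathcal F_V[-1]$. For a tight triple, Lemma 3.2 says that $\Psi$ is fully faithful on shifts of projectives, and hence on all of $D^b(Q)$.

In general, take $E_i$ and $\Phi$ from Lemma 3.1. Then $\Psi(E_i)=0$, so $\Psi(V)\cong\Psi(\widetilde V)$ in the notation of (1). The object $\widetilde V$ lies in $\Phi D^b(Q')$. Since $\Phi$ preserves Hom and Ext, the functor $\Psi\circ\Phi$ is the corresponding functor for $Q'$. Hence $\widetilde V\cong\widetilde{V'}$.

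The representations $V,V',E_i$ are all semistable for $-\langle\cdot,\beta\rangle$. In the Grothendieck group of that abelian category, (1) gives $[V]-[V']=\sum n_i[E_i]$. The dimension vectors of the $E_i$ are linearly independent, so all $n_i$ vanish. Thus $V$ and $V'$ have the same stable factors. ∎

## 4. Theta divisors have rational singularities

In this section $\sigma=\langle\alpha,\cdot\rangle$, the vector $\beta$ is **$\sigma$-stable**, and $M=M(\beta,\sigma)$ has dimension at least $2$. Let $D_V\subset R^{ss}_\beta$ and $\Theta_V\subset M$ be the zero schemes of $\vartheta^V$.

**Theorem 4.1.** For general $V\in R_\alpha$, both $D_V$ and $\Theta_V$ are irreducible normal varieties with rational singularities.

**Lemma 4.2.** Let $\kappa\hookrightarrow\alpha$, and let $C$ be a quotient of dimension $\nu$ of some $W\in R^{ss}_\beta$. Then $\operatorname{Ext}(K,C)=0$ for some $K$ of dimension $N\kappa$, $N\geq1$. In particular $\langle\kappa,\nu\rangle\ge0$. If equality holds, then $\operatorname{ext}(\alpha-\kappa,\nu)=0$.

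*Proof.* Choose $V$ of dimension $N\alpha$ with $V\perp W$. By (F1) it has a subrepresentation $K$ of dimension $N\kappa$. Then $\operatorname{Ext}(V,C)=\operatorname{Ext}(K,C)=0$. If $\langle\kappa,\nu\rangle=0$, then also $\operatorname{Hom}(K,C)=0$, and so $\operatorname{Ext}(V/K,C)=0$. Apply (F1). ∎

The next lemma is where stability enters.

**Lemma 4.3.** Let $0\ne\gamma\hookrightarrow\beta$ and $\nu=\beta-\gamma$. A general $V\in R_\alpha$ has the following property. If $K\subset V$ satisfies $\langle K,\nu\rangle=0$, and $C$ is a $\nu$-dimensional quotient of any $W\in R^{ss}_\beta$, then $\operatorname{Ext}(K,C)=0$.

*Proof. Step 1: the largest $K$.* For general $V$, the dimension vectors of subrepresentations are exactly those $\hookrightarrow\alpha$. By Lemma 4.2, the additive function $\langle\cdot,\nu\rangle$ is nonnegative on them. So the subrepresentations on which it vanishes are closed under sums. Let $K_V$ be the largest one. Its dimension vector $\kappa$ does not depend on the general point $V$. It suffices to treat $K=K_V$.

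Since $K_V$ is the only subrepresentation of dimension $\kappa$, (F1) and (F2) give $\kappa\circ(\alpha-\kappa)=1$. Take the exceptional sequence $E_i$ of Lemma 2.1. The incidence variety of $\kappa$-dimensional subrepresentations is irreducible and birational to $R_\alpha$. So $(K_V,V/K_V)$ is a general pair. Therefore $V/K_V$ is filtered by the $E_i$, and $K_V$ lies in the open set
$$U_1=\{K\in R_\kappa:K\perp E_i\text{ for all }i\}.$$

*Step 2: quotients of a general $W$.* Fix one general $V_1$. Let $W\in R_\beta$ be stable with $V_1\perp W$, and let $C$ be a quotient of dimension $\nu$. Then $K_{V_1}\perp C$. Form the triangle $E_C\to C\to\widetilde C$ of (1).

We have $\operatorname{RHom}(K_{V_1},\widetilde C)=0$, because $K_{V_1}$ is perpendicular to $C$ and to the $E_i$. We also have $\operatorname{RHom}(V_1/K_{V_1},\widetilde C)=0$. Hence $V_1\perp H^0(\widetilde C)$, and $H^0(\widetilde C)$ is semistable.

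The composite $W\to C\to H^0(\widetilde C)$ is not injective, since $\gamma\ne0$. As $W$ is stable, it is zero. So $H^0(E_C)\to C$ is surjective. It follows that $\operatorname{Ext}(K,C)=0$ for **every** $K\in U_1$.

*Step 3: all semistable $W$.* Since $\gamma\hookrightarrow\beta$, the quotients in Step 2 fill a dense open set $U_2\subset R_\nu$. The polynomial $\vartheta(K,C)$ has no zero on $U_1\times U_2$. So each of its irreducible factors involves only $K$ or only $C$. Write $\vartheta(K,C)=f(K)g(C)$, where $f$ has no zero on $U_1$.

Thus $\kappa\circ\nu=1$. By (F5), $g^N$ spans $\mathrm{SI}(Q,\nu)_{N\langle\kappa,\cdot\rangle}$ for all $N$. If $C$ is a quotient of any semistable $W$, Lemma 4.2 shows that one of these spaces does not vanish at $C$. So $g(C)\ne0$, and $K_V\perp C$. ∎

We now count jets. The count for $s=1$ below is Belkale's stratification by rank [Be]. We use Mustață's criterion [Mu, Theorem 0.1 and Proposition 1.4]: a local complete intersection variety of dimension $r$ has rational singularities if, for every $s$, its $\mathbb C[t]/t^s$-points centred in the singular locus form a set of dimension less than $sr$.

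**Proof of Theorem 4.1.** Let $U\subset R_\alpha$ be a dense open set on which $\vartheta^V\neq0$, all subrepresentations have dimension $\hookrightarrow\alpha$, and Lemma 4.3 holds for every $\gamma$. Put
$$X=U\times R^{ss}_\beta,\qquad r=\dim X,\qquad n=\sum_x\alpha(x)\beta(x).$$
Then $\partial_{V,W}$ is an $n\times n$ matrix. Define the scheme
$$H=\{(V,W,\phi)\in X\times(\mathbb C^n\setminus0):\partial_{V,W}\phi=0\}.$$
Every component has dimension at least $r$.

*Smooth points.* At a point of $H$, put $K=\ker\phi$ and $C=\operatorname{coker}\phi$. The cokernel of the Jacobian of the equations is $\operatorname{Ext}(K,C)$. Indeed, dividing by the variations of $V$ and $W$ leaves $\bigoplus_a\operatorname{Hom}(K_{ta},C_{ha})$, and the variations of $\phi$ then give the image of $\partial_{K,C}$.

Suppose $\langle K,C\rangle=0$, and let $\gamma\ne0$ be the dimension vector of $\operatorname{im}\phi$. Lemma 4.2 gives $\operatorname{ext}(\gamma,\beta-\gamma)=0$, so $\gamma\hookrightarrow\beta$. Lemma 4.3 then gives $\operatorname{Ext}(K,C)=0$. Therefore
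$$\langle\ker\phi,\operatorname{coker}\phi\rangle\ge1\quad\text{at every singular point of }H.\tag{4}$$

*Jets.* Consider points $(V,W,\phi)$ of $H$ over $\mathbb C[t]/t^s$. Stratify them by the Smith normal forms of the $\phi_x$, and choose bases that put $\phi$ in that form. Label each row and column by the valuation $e\in\{0,\dots,s\}$ of its diagonal entry, with $e=s$ for a zero row or column. For $1\le j\le s$, let $\kappa_j(x)$ and $\nu_j(x)$ count the columns and the rows of $\phi_x$ with label at least $j$.

For vertices $x,y$, consider the linear map $(A,B)\mapsto B\phi_x-\phi_yA$. Its image consists of the matrices whose $(v,u)$ entry is divisible by $t^{\min(e(u),e(v))}$. So its cokernel has dimension $\sum_j\kappa_j(x)\nu_j(y)$.

For $x=y$, this is the codimension of the orbit of $\phi_x$. For an arrow $x\to y$, it is the number of dependent linear equations imposed on $(V,W)$. A nonempty stratum therefore has dimension
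$$\Big(sn-\sum_{j,x}\kappa_j(x)\nu_j(x)\Big)+\Big(sr-sn+\sum_{j,a}\kappa_j(ta)\nu_j(ha)\Big)=sr-\sum_{j=1}^s\langle\kappa_j,\nu_j\rangle.$$

The reduction modulo $t$ of $\phi^{-1}(t^jW)$ is a subrepresentation of $V/tV$ of dimension $\kappa_j$. The reduction of $\{w:t^{j-1}w\in\operatorname{im}\phi\}$ is a subrepresentation of $W/tW$ with quotient of dimension $\nu_j$. So every term $\langle\kappa_j,\nu_j\rangle$ is nonnegative, by Lemma 4.2. Over singular points the first term is positive, by (4).

For $s=1$, this shows that $H$ is a local complete intersection of pure dimension $r$. For $s=2$, it gives $\dim H_{\rm sing}+(r+1)<2r$. So $H_{\rm sing}$ has codimension at least $2$, and $H$ is normal. Mustață's criterion, applied to each component, shows that $H$ has rational singularities. So does $\mathbb PH=H/\mathbb C^*\subset X\times\mathbb P^{n-1}$.

*Descent.* Let $D=\{\vartheta=0\}\subset X$, and let $\pi:\mathbb PH\to D$ be the projection. The scheme $\mathbb PH$ is cut out by a regular section of $\mathcal O(1)^{\oplus n}$. Pushing forward its Koszul complex gives $\mathcal O_X\xrightarrow{\ \vartheta\ }\mathcal O_X$. Hence $R\pi_*\mathcal O_{\mathbb PH}=\mathcal O_D$.

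The map $\pi$ is birational, since its fibres are projective spaces and both sides have pure dimension $r-1$. So $D$ is normal with rational singularities. Generic smoothness and generic base change, applied to a resolution of $D$, give the same for the general fibre $D_V$. By [Bo] it also holds for the quotient $\Theta_V$.

Finally, $H^1(M,L^{-1})=0$ by (2), so $\Theta_V$ is connected and hence irreducible. The components of $D_V$ are disjoint, closed and invariant, so they have disjoint images in $\Theta_V$. Thus $D_V$ is irreducible too. ∎

## 5. The theta map

Keep the hypotheses of §4, and put $c=\alpha\circ\beta$. By (F2), the rule $V\mapsto[\vartheta^V]$ defines a rational map $M^\vee\dashrightarrow\mathbb P^{c-1}$.

**Theorem 5.1.** The general fibre of this map has dimension at most $q=h^2(M,L^{-1})$. Hence $\dim M^\vee\le c-1+q$. If $\dim M\ge3$, then $q=0$ and the map is generically finite onto its image.

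For Kronecker quivers with $\beta=(1,1)$, the last statement is a theorem of Reichstein and Vistoli [RV].

*Proof.* Take $V$ general. By (F5) we have $c\ge2$. So the irreducible divisor $\Theta_V$ moves with $V$, and it meets the stable locus. Let $Y$ be its set of smooth stable points, and let $D^\circ\subset D_V$ be the preimage of $Y$. Choose a projective resolution $\widetilde\Theta\to\Theta_V$ that is an isomorphism over $Y$. By Theorem 4.1 and (2),
$$\dim\operatorname{Pic}\widetilde\Theta=h^1(\mathcal O_{\widetilde\Theta})=h^1(\mathcal O_{\Theta_V})=q.$$

Partition $\{V'\in R_\alpha:\vartheta^{V'}\in\mathbb C^*\vartheta^V\}$ into finitely many smooth irreducible varieties, and let $T$ be one of them. We must show that its image in $M^\vee$ has dimension at most $q$.

For $V'\in T$, the sheaf $\mathcal F_{V'}$ is the cokernel of a square matrix whose determinant defines $D_V$. So it is maximal Cohen–Macaulay on the normal variety $D_V$, and hence reflexive. At smooth points of $D_V$ the matrix has corank exactly one.

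The sheaves $\mathcal F_{V'}\otimes\mathcal F_V^{-1}$ therefore form an equivariant line bundle on $T\times D^\circ$. Scalars act trivially on it, so it descends to $T\times Y$. It then extends to the smooth variety $T\times\widetilde\Theta$. This gives a morphism $T\to\operatorname{Pic}\widetilde\Theta$.

Along one fibre of this morphism, the equivariant isomorphism class of $\mathcal F_{V'}|_{D^\circ}$ is constant. A reflexive extension to $D_V$ is determined by one integer for each prime divisor in $D_V\setminus D^\circ$. So only countably many sheaves $\mathcal F_{V'}$ occur along the fibre. By Proposition 3.3, the image of the fibre in $M^\vee$ is countable. It is constructible, so it is finite. This proves the bound. The last assertion follows from (2). ∎

When $M$ is a surface, the following lemma controls the term $q$.

**Lemma 5.2.** Let $\beta$ be stable for a weight $\sigma$, and suppose $\dim M(\beta,\sigma)=2$. Then
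$$P_{\beta,\sigma}(N)=1+\tfrac12(\ell N^2+kN)$$
for integers $\ell\ge1$ and $k\ge\sqrt{5\ell}$. If $\sigma=\langle\alpha,\cdot\rangle$, then $\dim M^\vee\le\ell+1$.

*Proof.* Since $\langle\beta,\beta\rangle=-1$, the vector $\beta$ is indivisible. So for a generic weight near $\sigma$, all semistable points are stable. Its moduli space $S$ is a smooth projective surface with a birational morphism $S\to M$. It is unirational, and hence rational.

By Lemma 3.1 we may present $S$ by a tight triple. The tangent bundle lies in the exact sequence
$$0\to\mathcal O_S\to\bigoplus_x\mathcal End(\mathcal W_x)\to\bigoplus_a\mathcal Hom(\mathcal W_{ta},\mathcal W_{ha})\to T_S\to0.$$
Lemma 3.2 gives $H^1(T_S)\cong H^3(\mathcal O_S)=0$. By Riemann–Roch and Noether's formula,
$$0\le\chi(T_S)=2K_S^2-10.$$
So $K_S^2\ge5$, and $h^0(-K_S)\ge K_S^2+1>0$.

Pull $L$ back to $S$, where it is nef and big. Put $\ell=L^2$ and $k=-K_S\cdot L\ge0$. The Hodge index theorem gives $k^2\ge5\ell$. Since $M$ has rational singularities, Riemann–Roch on $S$ gives the formula for $P_{\beta,\sigma}$.

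Finally, $c=\chi(L)$ and $q=\chi(L^{-1})$ by (2). So $c-1+q=\ell+1$, and Theorem 5.1 applies. ∎

## 6. The lower bounds and multiplicity three

**The inequality in Theorem A.** The function $m$ is nondecreasing, and $(d+3)/2\le m(d)\le d+1$ for $d\ge1$. For $d,d'\geq1$ we have $(d+3)(d'+3)/4\ge d+d'+1$. Hence
$$m(d)\,m(d')\ge m(d+d')\qquad\text{for all }d,d'\ge0.\tag{5}$$

Restrict $Q$ to the support of $\alpha$. By (F2), $\sigma=-\langle\cdot,\beta\rangle$ for a dimension vector $\beta$, and $P(N)=\alpha\circ N\beta$. Let $\beta=\sum b_i\beta_i$ be the $\langle\alpha,\cdot\rangle$-stable decomposition. Applying (F4) to $N\beta$ gives $P=\prod P_i$, with factors of three kinds.

* **$\langle\beta_i,\beta_i\rangle\ge0$.** Put $e=\alpha\circ\beta_i$. Then $P_i(N)=\binom{e+Nb_i-1}{Nb_i}$ has degree $e-1$, and $P_i(1)\ge e$.
* **$\langle\beta_i,\beta_i\rangle\le-2$.** Then $P_i(N)=\alpha\circ N\beta_i$. Theorem 5.1 gives $P_i(1)\ge\deg P_i+1$.
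* **$\langle\beta_i,\beta_i\rangle=-1$.** Again $P_i(N)=\alpha\circ N\beta_i$. Lemma 5.2 gives $\deg P_i\le\ell+1$ and $P_i(1)\ge1+\frac12(\ell+\sqrt{5\ell})$. So $P_i(1)\geq m(\ell+1)$.

In every case $P_i(1)\ge m(\deg P_i)$. By (5), $P(1)\ge m(\deg P)$. Solving this inequality for $d$ gives the displayed bound in Theorem A. ∎

**The inequality in Theorem B.** By the face theorem, $\sum a_i\gamma_i$ is the $\sigma$-stable decomposition of $\alpha$. So $P_{\gamma_i,\sigma}$ has degree $d_i$. Apply Theorem A to each factor of (3) at $N=1$. ∎

**Proof of Theorem C.** Apply (3) to $\alpha$. Real roots contribute the factor $1$, and every other root contributes at least $2$ at $N=1$. Since $3$ is prime, exactly one imaginary root $\gamma$ occurs. Let $a$ be its multiplicity.

If $\langle\gamma,\gamma\rangle=0$, then $P_{\gamma,\sigma}(N)=eN+1$ and $\binom{e+a}a=3$. So $(e,a)$ is $(2,1)$ or $(1,2)$. These give $2N+1$ and $\binom{N+2}2$.

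Otherwise $P=P_{\gamma,\sigma}$ has degree at least $2$. The degree is exactly $2$, because $m(3)=4$. Lemma 5.2 gives $\ell+k=4$ with $k\ge\sqrt{5\ell}$. So $(\ell,k)=(1,3)$, and $P(N)=\binom{N+2}2$. ∎

## 7. Sharpness

For $d=0,1$, use an LR coefficient equal to $1$ and the coefficient $c^{321}_{21,21}=2$. Now let $d\ge2$ and $\ell=d-1$. Let $n$ be the least integer with $n\ge\sqrt{5\ell}$ and $n\equiv\ell\pmod2$. Then $m(d)=1+(\ell+n)/2$. The number $\Delta=n^2-5\ell$ is even, and $0\le\Delta<4n-4$.

**Lemma 7.1.** There are integers $w_1,\dots,w_5>0$ with
$$\sum w_i=2n,\qquad\sum w_i^2=n^2-\ell,\qquad w_i+w_j\le n\quad(i\ne j).$$

*Proof.* Given the first equation, the second says that $5\sum w_i^2-(2n)^2=\Delta$.

If $\Delta<7$, then $\Delta\in\{0,4,6\}$, since $\Delta$ is a square modulo $5$. Choose $w_i$ with sum $2n$ that differ by at most one. Then $5\sum w_i^2-(2n)^2$ also lies in $\{0,4,6\}$ and is congruent to $\Delta$ modulo $5$. So it equals $\Delta$.

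If $\Delta\ge7$, we use Cauchy's classical argument. Choose an odd $w_5$ with $|5w_5-2n|\le5$. Then $a=n^2-\ell-w_5^2$ and $b=2n-w_5$ are odd, and
$$5(4a-b^2)=4\Delta-(5w_5-2n)^2>0.$$
Since $4a-b^2\equiv3\pmod 8$, it is a sum $x^2+y^2+z^2$ of three odd squares. Choose the sign of $z$ so that $4\mid b+x+y+z$. Let $w_1,\dots,w_4$ be the integers $(b\pm x\pm y\pm z)/4$ with an even number of minus signs. They have sum $b$ and sum of squares $a$.

In both cases $\sum(w_i-2n/5)^2=\Delta/5$. By Cauchy–Schwarz,
$$w_i+w_j\le\frac{4n+\sqrt{6\Delta}}5<n+1,$$
because $6\Delta<24(n-1)\le(n+5)^2$. These pair inequalities and $\sum w_i=2n$ give $w_i\ge0$. If some $w_i$ were zero, the other four would equal $n/2$, forcing $\ell=0$. ∎

Let $Q$ have five outer vertices, each with one arrow to a central vertex. Listing the centre first, put
$$\alpha=(n;w_1,\dots,w_5),\qquad\beta=(2;1,1,1,1,1).$$
Then $\langle\alpha,\cdot\rangle=(-n;w_1,\dots,w_5)$. Since $0<w_i<n$, five distinct lines in $\mathbb C^2$ form a stable representation. Its moduli space is a surface.

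The number $\alpha\circ\beta$ is the dimension of $(\bigotimes_i\operatorname{Sym}^{w_i}\mathbb C^2)^{SL_2}$. This is the coefficient of $t^n$ in $(1-t)^{-4}\prod_i(1-t^{w_i+1})$. Any three $w_i$ have sum at least $n$, so
$$\alpha\circ\beta=\binom{n+3}3-\sum_i\binom{n-w_i+2}3+\sum_{i<j}\binom{n-w_i-w_j+1}3=1+\frac{n^2-\sum w_i^2+n}2.$$
Thus $\alpha\circ\beta=m(d)$. The same calculation gives $N\alpha\circ\beta=1+(\ell N^2+nN)/2$. By Lemma 5.2, $P(N)=\alpha\circ N\beta$ has degree at most $\ell+1$.

Let $\alpha=\sum a_i\gamma_i$ be the stable decomposition for $\sigma=-\langle\cdot,\beta\rangle$, and put $d_i=1-\langle\gamma_i,\gamma_i\rangle$. On $\ker\sigma$ the Euler form is symmetric, since it equals $\sum u_jv_j-u_0v_0$ there. So the $\gamma_i$ are pairwise orthogonal by (F4), and $\ell=-\langle\alpha,\alpha\rangle=\sum a_i^2(d_i-1)$. By (3),
$$1\ge\deg P-\ell=\sum_i\big(a_id_i-a_i^2(d_i-1)\big).$$
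Every summand is at least $1$, so there is only one. Since $\ell>0$, it has $d_1\geq2$ and $a_1=1$. Hence $\alpha$ is $\sigma$-stable and $\deg P=d$.

By the Cauchy formula, $P(N)$ is the coefficient of the Schur function $s_{((2N)^n)}$ in $\prod_is_{(N^{w_i})}$. Let $\nu/\lambda$ be the skew shape made of five columns of heights $w_i$, placed corner to corner, and let $\mu=(2^n)$. Then $P(N)=c^{N\nu}_{N\lambda,N\mu}$. This completes Theorem A.

For equality in Theorem B, take a disjoint union with one component for each pair $(a_i,d_i)$. For $d_i\ge2$, use the example above. For $d_i\le1$, use two vertices joined by $d_i+1$ parallel arrows, with dimension vector $(a_i,a_i)$ and weight $(1,-1)$. ∎

## 8. Finiteness

**Theorem 8.1.** For each $d\ge2$ there is a finite list of pairs $(Q_1,\alpha_1)$ with the following property. Whenever $\alpha$ is $\sigma$-stable and $\dim M(\alpha,\sigma)=d$, the graded ring $A(\alpha,\sigma)$ is isomorphic to $A(\alpha_1,\tau)$ for some listed pair and some weight $\tau$.

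In particular, only finitely many such varieties $M(\alpha,\sigma)$ exist in each dimension.

Reflection functors for $Q$ exist only at sinks and sources. We pass to the preprojective algebra $\Pi$, where they exist at every vertex. A $\Pi$-module has maps in both directions along each edge. At each vertex $x$ they form, with fixed signs, a complex
$$V_x\xrightarrow{\ \rm out\ }\bigoplus_{y\sim x}V_y\xrightarrow{\ \rm in\ }V_x.$$
Neighbours are counted with multiplicity. Let $e_x$ be the simple root at $x$, and $s_x$ its reflection. We use two known facts.

* **Nilpotent modules [Lu, Theorem 12.3].** The variety of nilpotent $\Pi$-modules of dimension $\alpha$ has pure dimension $\dim R_\alpha$. So $R_\alpha$, with all reversed arrows zero, is one of its components.
* **Reflection functors [BKT, §5; SY].** If $\theta(e_x)>0$, the map "out" is injective on $\theta$-semistable modules. Replace $V_x$ by its cokernel, with the projection as the new "in" and the map induced by $\mathrm{out}\circ\mathrm{in}$ as the new "out". This is an equivalence onto the $(\theta\circ s_x)$-semistable modules, acting on dimension vectors by $s_x$. For $\theta(e_x)<0$, use the inverse construction with the kernel of "in".

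These constructions work in families, so they give isomorphisms of stacks. They preserve nilpotence, since a module and its reflection are related by a morphism that is the identity away from $x$.

**Proof of Theorem 8.1.** *Step 1: a tight model.* Put $A=A(\alpha,\sigma)$. Consider all triples $(Q,\alpha,\theta)$ such that $\alpha$ is $\theta$-stable, $M(\alpha,\theta)$ has dimension $d$, and $A$ is the section ring of some line bundle on $M(\alpha,\theta)$. Choose one with the fewest vertices.

The conditions survive a small change of $\theta$, by pulling back the line bundle. So we may assume that $\theta$ is real and that the only integer vectors in its kernel are proportional to $\alpha$. By Lemma 3.1 and minimality, the triple is tight.

Put $\mathcal X=[R^{ss}_\alpha/G_\alpha]$, with universal bundles $\mathcal V_x$. By tightness, $\operatorname{Pic}\mathcal X$ is the character group of $G_\alpha$. In other words,
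$$\text{the classes }\det\mathcal V_x\text{ form a basis of }\operatorname{Pic}\mathcal X.\tag{6}$$
Also, the sections of any line bundle on $\mathcal X$ form the corresponding weight space of $\mathrm{SI}(Q,\alpha)$.

It therefore suffices to show that only finitely many stacks $\mathcal X$ arise. We can then list one tight presentation of each.

*Step 2: reflections.* The stack $\mathcal X$ is a reduced irreducible component of the stack of nilpotent semistable $\Pi$-modules. Since $\langle\alpha,\alpha\rangle<0$, the weight $\theta$ vanishes on no real root. So we may apply any sequence of reflections. Each preserves (6), because it replaces $\det\mathcal V_x$ by $(\det\mathcal V_x)^{-1}\otimes\bigotimes_{y\sim x}\det\mathcal V_y$.

Reflect as long as the total dimension decreases. We reach a vector $\delta$ with
$$f(x):=\sum_{y\sim x}\delta(y)-2\delta(x)\ge0\ \text{ for all }x,\qquad\sum_x\delta(x)f(x)=e:=2(d-1).$$
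By (6), $\delta$ is sincere. The underlying graph $\Gamma$ of $Q$ is connected, because $\alpha$ is sincere and stable.

For fixed $(Q,\delta)$ there are finitely many components of the nilpotent variety, and finitely many semistable loci. So it remains to bound $\Gamma$ and $\delta$ in terms of $d$.

*Step 3: constant chains are short.* Let $v_0,\dots,v_{r+1}$ be a path of distinct vertices on which $\delta$ has constant value $k$, with $v_1,\dots,v_r$ of degree $2$. We claim that
$$r\le(k+1)(k+2).$$

Reflections at $v_1,\dots,v_r$ fix $\delta$ and generate a finite Weyl group. Using them, we may assume $\theta(e_{v_i})>0$ for $1\le i\le r$. Write $V_i=V_{v_i}$. Let $a$ denote the maps $V_i\to V_{i+1}$, and $b$ the maps $V_{i+1}\to V_i$. After adjusting signs, $ab=ba$ on $V_1,\dots,V_r$. Put
$$A_i=\ker(b^i:V_i\to V_0),\qquad B_i=\ker(a^{r+1-i}:V_i\to V_{r+1}).$$

Both systems of subspaces are preserved by $a$ and $b$. Their intersection is a submodule supported on $v_1,\dots,v_r$, so it vanishes by semistability. Hence $a$ is injective on the $A_i$, and $b$ is injective on the $B_i$. In particular $\dim B_i$ is nonincreasing in $i$.

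Suppose $r>(k+1)(k+2)$. At a general point of $\mathcal X$, the number $\dim B_j$ is then constant on $k+3$ consecutive indices $i-k-1,\dots,i+1$ in $[1,r]$. For $j\in\{i-1,i,i+1\}$, the injection
$$a^k:V_{j-k}/B_{j-k}\to V_j/B_j$$
is bijective. Nilpotence gives $b^ka^k=(ba)^k=0$ on $V_{j-k}$. So $a^kV_{j-k}\subset A_j$, and $V_j=A_j\oplus B_j$.

The dimensions of $A_j$ and $B_j$ are upper semicontinuous, and $A_j\cap B_j=0$ everywhere. So these three decompositions hold at **every** point of $\mathcal X$, with the same dimensions. Thus $a:A_{i-1}\to A_i$ and $b:B_{i+1}\to B_i$ are everywhere bijective. The complex at $v_i$ is then an exact sequence of vector bundles
$$0\to\mathcal V_{v_i}\to\mathcal V_{v_{i-1}}\oplus\mathcal V_{v_{i+1}}\to\mathcal V_{v_i}\to0.$$
Taking determinants contradicts (6). This proves the claim.

*Step 4: bounding the graph.* This step is similar to the analysis of the fundamental set in [Do]. Call $x$ *special* if $f(x)>0$. There are between $1$ and $e$ special vertices, and each has $\delta(x)\le e$. Adjacent vertices satisfy $\delta(y)\le(e+2)\delta(x)$. It follows that all degrees are at most $(e+2)^2$.

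Deleting the special vertices therefore leaves boundedly many components $\Gamma'$. On each of them we have
$$2\delta(x)\ge\sum_{y\sim x,\ y\in\Gamma'}\delta(y),$$
with strict inequality at the vertices adjacent to special ones. So $\Gamma'$ is a Dynkin diagram [Ka, Theorem 4.3].

Let $h$ be the highest root of $\Gamma'$. It satisfies $1\le h(x)\le6$ and $2h(x)\ge\sum_{y\sim x}h(y)$ in $\Gamma'$. If $\delta/h$ attains its maximum at a vertex with no special neighbour, it also attains it at all neighbours of that vertex. So the maximum is attained next to a special vertex. Hence $\delta\le6e(e+2)$ everywhere.

A Dynkin diagram has at most four vertices of degree different from $2$. So boundedly many vertices of $\Gamma$ are special or have degree different from $2$. The other vertices form boundedly many paths, along which $\delta$ is an arithmetic progression. The nonconstant progressions are short because $\delta$ is bounded. The constant ones are short by Step 3. Thus $\Gamma$ and $\delta$ are bounded. ∎

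The last lemma plays the role of the Main Lemma of [GPS]. Its stabilization argument resembles that of Sam and Snowden [SS].

**Lemma 8.2.** For fixed $Q$, $\alpha$ and $c$, only finitely many polynomials $P_\sigma=P_{\alpha,\sigma}$ satisfy $1\le P_\sigma(1)\le c$.

*Proof.* The domain $\mathrm{SI}(Q,\alpha)$ has finitely many homogeneous generators, of weights $\tau_i$. Multiplication by their powers shows that $P_{\sigma+\tau_i}\ge P_\sigma$ on $\mathbb N$.

Suppose the weights $\sigma_j=\sum_in_{ij}\tau_i$, with $j\geq0$ and $n_{ij}\in\mathbb N$, give distinct polynomials with $P_{\sigma_j}(1)\le c$. Pass to a subsequence in which each $n_{ij}$ is constant or strictly increasing in $j$. Let $\tau$ be the sum of the $\tau_i$ of the second kind. For each $j$ there is $j'\geq j$ with
$$P_{\sigma_0+j\tau}\le P_{\sigma_j}\le P_{\sigma_0+j'\tau}.\tag{7}$$
In particular $P_\tau(j)\le c$ for all $j$. So $P_\tau\equiv1$.

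The bigraded algebra $\bigoplus_{N,n\ge0}\mathrm{SI}(Q,\alpha)_{N\sigma_0+n\tau}$ is the invariant ring of $G_\alpha$ on $R_\alpha\times\mathbb C^2$, so it is finitely generated. Its part with $N=0$ is $\mathbb C[g]$, where $g$ has degree $(0,1)$. Choose $n_0$ so that all other generators have degrees $(N,n)$ with $n\le n_0N$.

Multiplication by $g$ is then bijective from degree $(N,n)$ to degree $(N,n+1)$ whenever $n\ge n_0N$. So $P_{\sigma_0+j\tau}$ is independent of $j$ for $j\ge n_0$. By (7), so is $P_{\sigma_j}$. This is a contradiction. ∎

**Proof of Theorem D.** Apply (3) to $\alpha$ and discard the factors equal to $1$. At most $\log_2c$ factors remain. Each comes from a stable imaginary root $\gamma$ of multiplicity less than $c$, with $P_{\gamma,\sigma}(1)\le c$. So it suffices to show that there are finitely many such polynomials $P_{\gamma,\sigma}$.

By Theorem A, their degrees are less than $2c$. In degree $1$ they have the form $eN+1$ with $e<c$. In each degree $d\ge2$, Theorem 8.1 reduces to finitely many pairs $(Q_1,\alpha_1)$, and Lemma 8.2 applies to each pair. ∎
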